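\documentclass[11pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\def\<{\langle}
\def\>{\rangle}
\def\d{{\rm d}}
\def\i{{\rm i}}
\def\A{\mathcal{A}}
\def\L{\mathcal{L}}
\def\E{\mathbb{E}}
\def\R{\mathbb{R}}
\def\T{\mathbb{T}}
\def\Z{\mathbb{Z}}
\def\eps{\varepsilon}
\newcommand{\ren}[1]{{:\!#1\!:}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}

\title{Gibbs solutions of the Euler and Landau--Lifshitz--Navier--Stokes equations\\ in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct stationary solutions of the Euler and the Landau--Lifshitz--Navier--Stokes equations on the torus of dimension $d\geq3$ whose law at each time is the Gibbs measure of the kinetic energy, that is, velocity white noise. They are limits of Galerkin approximations on suitably chosen sets of modes, with no counterterm and no rescaling of the nonlinearity. A sparser sequence of truncations converges almost surely. For the Euler equations its limit is a measure preserving flow, which is also the limit of the energy conditional ensembles. The solutions are not unique, and for the viscous equations spherical truncations cannot produce one.
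\end{abstract}

\section{Introduction}

Let $\T^d=(\R/2\pi\Z)^d$ carry the normalized Lebesgue measure, and put $\Z_0^d=\Z^d\setminus\{0\}$. A real divergence free field of mean zero is written $u=\sum_{k\in\Z^d_0}u_k{\rm e}^{\i k\cdot x}$, with $k\cdot u_k=0$ and $u_{-k}=\overline{u_k}$. Let $\Pi_k$ be the orthogonal projection onto $k^\perp$. The Gibbs measure of the kinetic energy is the centered Gaussian measure $\mu$ with
$$\E[u_k\otimes u_l]={\bf 1}_{\{k+l=0\}}\Pi_k .$$
It is carried by $H^{-s}$ exactly when $s>d/2$, and it is formally invariant for
\begin{equation}\label{eq}
\d u+\Pi\,{\rm div}(u\otimes u)\,\d t=-\nu(-\Delta)^\theta u\,\d t+\sqrt{2\nu}\,(-\Delta)^{\theta/2}\,\d W.
\end{equation}
Here $\Pi$ is the Leray projection and $W$ is a Wiener process such that $W(1)$ has law $\mu$. For $\nu=0$ these are the Euler equations, and $\mu$ is the equilibrium ensemble of Lee \cite{Lee} and Hopf \cite{Hopf}. For $\nu>0$ and $\theta=1$ they are the Landau--Lifshitz--Navier--Stokes equations of a fluid with thermal noise \cite{LL}.

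By a \emph{truncation} we mean a finite set $\Lambda=-\Lambda\subset\Z^d_0$, for instance the ball $\Gamma_K=\{k\in\Z_0^d:|k|\leq K\}$. Let $P_\Lambda$ be the corresponding Fourier projection. Set $\lambda_k=\nu|k|^{2\theta}$, and let $b_k$ be the linear map on tensors given by $b_k(v\otimes w)=-\i(k\cdot v)\Pi_kw$. The Galerkin system on $\Lambda$ is
\begin{equation}\label{galerkin}
\d u_k=\big(B_k^\Lambda(u)-\lambda_ku_k\big)\d t+\sqrt{2\lambda_k}\,\d W_k,\qquad
B^\Lambda_k(u)=\sum_{p,q\in\Lambda,\ p+q=k}b_k(u_p\otimes u_q),
\end{equation}
for $k\in\Lambda$. Take $v$ with law $\mu$, independent of $W$. The solution $u^\Lambda$ of \eqref{galerkin} with initial value $P_\Lambda v$ is then stationary.

The question is whether \eqref{eq} itself has a solution with marginal law $\mu$. The difficulty is that $\E|B_k^{\Gamma_K}|^2$ grows like $K^d$, so the nonlinear term has no value at a fixed time. As in the theory of energy solutions \cite{GoJ,GJ}, one has to integrate in time first. We write
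$$I_{p,q}(t)=\int_0^tu_p(r)\otimes u_q(r)\,\d r,\qquad \tn{X}_T=\Big(\E\sup_{0\leq t\leq T}|X(t)|^2\Big)^{1/2}.$$

\begin{definition}\label{def}
A Gibbs solution of \eqref{eq} is a stationary process $u$, with paths in $C([0,\infty);H^{-s})$ for some $s$ and with marginal law $\mu$, which has the following properties for all $k\in\Z_0^d$ and $T>0$.
\begin{itemize}
\item[\rm(i)] $\sum_{p+q=k}\tn{I_{p,q}}_T<\infty$, and the drift $\A_k=\sum_{p+q=k}b_k(I_{p,q})$ satisfies $\E|\A_k(t)|^2=o(t)$ as $t\downarrow0$.
\item[\rm(ii)] There is a Wiener process $W$ as above, whose increments after any time are independent of the past of $(u,W)$, such that almost surely, for all $t$,
$$u_k(t)=u_k(0)+\A_k(t)-\lambda_k\int_0^tu_k(r)\,\d r+\sqrt{2\lambda_k}\,W_k(t).$$
\item[\rm(iii)] The reversed process $-u(T-\cdot)$ satisfies {\rm(ii)} on $[0,T]$, with its own drift and Wiener process.
\end{itemize}
\end{definition}

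The series in (i) converges absolutely, so no choice of regularization enters the equation. Our principal theorem removes the cutoff in \eqref{galerkin}.

\begin{theorem}\label{main}
Let $d\geq3$, $\nu\geq0$ and $0<\theta<d/2$. There are $\beta>1$, integers $K_n\to\infty$ and increasing truncations $\Gamma_{K_n}\subset\Lambda_n\subset\Gamma_{K_n^\beta}$ such that $u^{\Lambda_n}$ converges in law, in $C([0,\infty);H^{-s})$ for every $s>d/2$, to a Gibbs solution of \eqref{eq}. For some $\kappa<\infty$ this solution satisfies
\begin{equation}\label{poly}
\sum_{p+q=k}\tn{I_{p,q}}_T\leq C_T|k|^\kappa,\qquad \big(\E|\A_k(t)|^2\big)^{1/2}\leq C|k|^\kappa t^{3/4}\quad(t\leq1).
\end{equation}
Infinitely many different laws are obtained in this way.
\end{theorem}

Let $u^\eps$ be any spatial mollification of this solution, and let $\phi$ be smooth and divergence free. By \eqref{poly} and dominated convergence, $\int_0^t\<u^\eps\otimes u^\eps,\nabla\phi\>\,\d r$ converges to $\<\A(t),\phi\>$ in the norm $\tn{\cdot}_T$, and the limit has zero quadratic variation. For $\nu>0$, therefore, $u$ is a stationary energy solution in the sense of Gubinelli and Jara \cite{GJ}.

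If we give up the polynomial dependence on $k$ in \eqref{poly}, so that the equation is understood mode by mode, the solution can be made a function of the data.

\begin{theorem}\label{flow}
Under the same assumptions, the truncations can be chosen so that $u^{\Lambda_n}$ converges almost surely in $C([0,\infty);H^{-s})$, for some $s=s(d,\theta)$, to a Gibbs solution $u(t)=\Phi_t(v,W)$. This solution is adapted to $(v,W)$ and is a Markov process. If $\nu=0$, the maps $\Phi_t$ depend on $v$ only, are defined for all $t\in\R$, preserve $\mu$, and satisfy
$$\Phi_{t+t'}=\Phi_{t'}\circ\Phi_t\quad\mu\mbox{-a.e.},\qquad t,t'\in\R.$$
There are infinitely many such families $\Phi$.
\end{theorem}

To our knowledge, no solution with marginal law $\mu$ was known for either of the two physical equations in dimension three. In the inviscid case, Albeverio and Cruzeiro \cite{AC} and Flandoli \cite{F} treated the much smoother enstrophy measure of the 2D Euler equations, and \cite{NPST,FS} extended this to the modified SQG equations. All these constructions need the nonlinear term to be square integrable.

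With noise, stationary solutions with law $\mu$ are known for hyperviscosity $\theta>d/2$; see \cite{GJ,GT} for $d=2$ and Jin and Perkowski \cite{JP} for $d\geq3$. Theorem \ref{main} covers the whole range below this threshold. The value $\theta=1$ has been studied with a fixed cutoff on large scales, or with a coupling constant that vanishes with the cutoff \cite{CK,JP}. Convex integration gives solutions in three dimensions for space-time white noise \cite{HZZ}, which is one derivative smoother than the Landau--Lifshitz noise, and in two dimensions for a fractional derivative of it \cite{LZ}. These works do not prescribe a Gaussian law. Absorbing a divergent nonlinearity by time integration and a choice of high frequencies is also reminiscent of Christ's weak solutions \cite{Christ}. Here, however, the approximations are unmodified Galerkin systems.

One step of our proof resembles the treatment of the energy by Flandoli and Luo \cite{FL}, whose conditioning we follow in Section 5. They split a divergent quadratic energy into a constant and a centered quadratic form, the renormalized energy, which they control in mean square. Static estimates of this kind hold at all times because the finite systems preserve the measure. They also survive conditioning on the energy, because the conditioned measure has a bounded density.

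A similar splitting appears here for a reservoir of high modes attached to a single mode $k$, and we put the divergent constant to work. Under the Euler part of the dynamics, the force $S_k$ of the reservoir obeys
$$\dot S_k=-\big(m_k+\ren{M_k}\big)u_k,$$
where $m_k$ is the mean of a matrix valued energy of the reservoir and $\ren{M_k}$ is its renormalized part. When $d\geq3$ the mean dominates. Then $u_k$ is a fast oscillator whose frequencies are tuned by the size of the reservoir, and products of detuned modes average out. The reservoirs are shielded from the modes added later by the same device. We borrow the picture of an oscillator bath \cite{FKM}, the use of frequency sets without unwanted interactions \cite{CKSTT}, and perturbed test functions \cite{PSV}.

Section 2 collects three facts on the truncated systems. The reservoirs are built in Section 3, and Theorem \ref{main} is proved in Section 4. Section 5 contains the proof of Theorem \ref{flow} and the convergence of the energy conditional ensembles. In Section 6 we show that balls cannot replace the sets $\Lambda_n$ in the Landau--Lifshitz case, and we list what remains open.

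\section{Preliminary results on the truncated systems}

In this section we bound time integrals, compare two truncations, and compute the force exerted by one pair of modes. The parameters $d,\nu,\theta$ are as in Theorem \ref{main}. Unless we say otherwise, the constants $c,C>0$ depend only on them.

\subsection{Time integrals of polynomials}

We write $\|\cdot\|$ for the mean square norm. Polynomials depend on finitely many modes and may take values in a finite dimensional complex Hilbert space. Derivatives are extended complex linearly.

The field $B^\Lambda$ has zero divergence and is orthogonal to $u$. Hence $A_\Lambda=B^\Lambda\cdot\nabla$ is antisymmetric on polynomials in $L^2(\mu)$. The process $u^\Lambda$ has generator $\L_0+A_\Lambda$, where $\L_0$ is the Ornstein--Uhlenbeck operator with rates $\lambda_k$. Its time reversal has generator $\L_0-A_\Lambda$. Put $\|F\|_1^2=\|F\|^2+\<F,-\L_0F\>$. If $F$ has degree at most $D\geq1$ and depends on the modes in $\Gamma_R$, then hypercontractivity and the Hermite expansion give
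\begin{equation}\label{hyper}
\|F\|_{L^r(\mu)}\leq(r-1)^{D/2}\|F\|\ \ (r\geq2),\quad \|\nabla F\|\leq\sqrt D\,\|F\|,\quad \|F\|_1\leq C\sqrt D\,R^\theta\|F\|.
\end{equation}
The next lemma is a form of the It\^o trick of \cite{GJ}.

\begin{lemma}\label{ito}
If $F$ and $\rho$ are polynomials in the modes of $\Lambda$, then
$$\Big\|\int_0^t(A_\Lambda F+\rho)(u^\Lambda(r))\,\d r\Big\|\leq C(1+t)\big(\|F\|_1+\|\rho\|\big).$$
\end{lemma}

\begin{proof}
Apply It\^o's formula to $u^\Lambda$ and to its reversal on $[0,t]$, and subtract. This gives
$$2\int_0^tA_\Lambda F(u^\Lambda(r))\,\d r=2F(u^\Lambda(t))-2F(u^\Lambda(0))-N_t+\hat N_t,$$
where the martingale terms satisfy $\|N_t\|^2=\|\hat N_t\|^2=2t\<F,-\L_0F\>$. By stationarity, the boundary terms have norm at most $4\|F\|$ in total, and the integral of $\rho$ has norm at most $t\|\rho\|$.
\end{proof}

\subsection{Comparison of two truncations}

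\begin{lemma}\label{gronwall}
Let $\Lambda\subset\Lambda'$ be truncations with $\Lambda\subset\Gamma_R$, $R\geq2$, and set
$$h(t)=\int_0^t\big(P_\Lambda B^{\Lambda'}-B^\Lambda\big)(u^{\Lambda'}(r))\,\d r.$$
Then, for $T\geq1$,
$$\E\sup_{t\leq T}\big|P_\Lambda u^{\Lambda'}(t)-u^\Lambda(t)\big|\leq\exp(CT^2R^{d+2})\,\tn{h}_T .$$
\end{lemma}

\begin{proof}
Put $x=u^\Lambda$ and $y=P_\Lambda u^{\Lambda'}$. They have the same initial value and the same noise, and $|B^\Lambda(x)-B^\Lambda(y)|\leq CR^{1+d/2}(|x|+|y|)|x-y|$. By Gronwall's lemma,
$$\sup_{t\leq T}|y-x|\leq\sup_{t\leq T}|h|\,\exp\Big(\nu R^{2\theta}T+CR^{1+d/2}\int_0^T(|x|+|y|)\,\d r\Big).$$
At each time, $x$ and $y$ are standard Gaussian vectors of dimension at most $CR^d$. Thus $\E{\rm e}^{a|x|}=\E{\rm e}^{a|y|}\leq\exp(CaR^{d/2}+a^2/2)$ for $a\geq0$. The Cauchy--Schwarz inequality and Jensen's inequality in time give the claim.
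\end{proof}

\subsection{The force exerted by a pair of modes}

For $p+q=k$, the pair $\{p,q\}$ acts on $u_k$ through
$$Y_{k,p}=b_k(u_p\otimes u_q+u_q\otimes u_p).$$
Let $m_{k,p}=\E[Y_{k,p}\otimes\overline{Y_{k,p}}]$, regarded as an operator on $k^\perp$.

\begin{lemma}\label{pair}
There is $C_0$ such that, if $|p|\geq C_0|k|$ and the angle $\alpha$ between $p$ and $k$ lies in $[\pi/6,\pi/3]$, then $m_{k,p}$ is real and symmetric, with $\frac14\leq m_{k,p}\leq2|k|^2$.
\end{lemma}

\begin{proof}
For a real unit vector $e\in k^\perp$, put $T_e=k\otimes e+e\otimes k$, so that $e\cdot Y_{k,p}=-\i\,u_p\cdot T_eu_q$. Since $u_p$ and $u_q$ are independent,
$$e\cdot m_{k,p}e'=\<\Pi_pT_e\Pi_q,\Pi_pT_{e'}\Pi_q\>_{\rm HS}.$$
This is real and symmetric, and the upper bound follows from $|T_e|_{\rm HS}^2=2|k|^2$. Next, $|\Pi_pk|=|k|\sin\alpha$ and $|\Pi_pe|\geq\cos\alpha$, so
$$|\Pi_pT_e\Pi_p|_{\rm HS}^2\geq2|\Pi_pk|^2|\Pi_pe|^2\geq\tfrac38|k|^2.$$
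As $|\Pi_p-\Pi_q|\leq C/C_0$, the lower bound holds for large $C_0$.
\end{proof}

We call $f=\sqrt2\,{\rm Re}(e\cdot u_k)$, with $e$ as in the proof, a \emph{coordinate} of the mode $k$. Distinct pairs make orthogonal contributions to $A_{\Gamma_K}f$. So the lemma shows that $\|A_{\Gamma_K}f\|^2$ is of order $K^d$ as $K\to\infty$.

\section{Reservoirs and their renormalized energy}

In this section we enlarge a truncation $\Lambda$ to one that contains a given ball, while hardly disturbing the dynamics on $\Lambda$. We then show that the estimates already obtained for $\Lambda$ survive the enlargement.

\begin{proposition}\label{step}
There are integers $\beta=\beta(d,\theta)\geq2$ and $K_*\geq2$ with the following property. Let $K\geq K_*$ be an integer, $R=K^\beta$, and let $\Lambda\subset\Gamma_K$ be a truncation. Then there is a truncation $\Lambda'$, with $\Gamma_K\subset\Lambda'\subset\Gamma_R$, such that:
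\begin{itemize}
\item[\rm(i)] if $p,q\in\Lambda'$ and $p+q\in\Lambda$, then $p,q\in\Gamma_K$;
\item[\rm(ii)] if $k,l\in\Gamma_K$ are not both in $\Lambda$ and $k\neq\pm l$, then
$$u_k\otimes u_l=A_{\Lambda'}G_{k,l}+\rho_{k,l},\qquad R^\theta\|G_{k,l}\|+\|\rho_{k,l}\|\leq K^{-12d},$$
where $G_{k,l}$ and $\rho_{k,l}$ are polynomials in the modes of $\Lambda'$, of degree at most $3$ and $4$ respectively.
\end{itemize}
\end{proposition}

\begin{proof}
Put $\theta_1=\max(1,\theta)$, which is less than $d/2$, and fix an integer $\beta$ with
\begin{equation}\label{beta}
\beta(d/2-\theta_1)\geq15d+3 .
\end{equation}
We take $K$ large throughout. Let $\mathcal N=\Gamma_K\setminus\Lambda$, and let $\mathcal N_+$ contain one element of each pair $\pm k$ in $\mathcal N$.

\emph{Step 1: choice of the modes.} Let $L=(4K,0,\ldots,0)+8K\Z^d$, and note that $L=-L$. For each $k\in\mathcal N_+$, at least $c(R/K)^d$ points $p\in L$ satisfy $R/4\leq|p|\leq R/2$ and form an angle in $[\pi/6,\pi/3]$ with $k$. Since $|\mathcal N_+|\leq CK^d$, we can assign to each $k$ in turn
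$$N=\lfloor c'R^dK^{-2d}\rfloor$$
such points, in such a way that no point is used twice or together with its negative. We call them the \emph{anchors} of $k$. An anchor $p$ of $k$ gives four \emph{reservoir modes} $\pm p$, $\pm(k-p)$. Each lies within distance $K$ of $p$ or of $-p$. Hence all reservoir modes are distinct, and they belong to $\Gamma_R\setminus\Gamma_K$. Let $\Lambda'$ be the union of $\Gamma_K$ and the reservoir modes.

Consider a triad $x+y+z=0$ in $\Lambda'$. It cannot contain exactly one or three reservoir modes, because the first coordinate of the sum would then be within $3K$ of an odd multiple of $4K$. Suppose it contains two. The two nearby points of $L$ have a sum which lies in $8K\Z^d$ and has length at most $3K$, so they are opposite. Since the third mode is nonzero, we conclude:
\begin{equation}\label{triads}
\mbox{the only triads containing a reservoir mode are }\pm\{p,\,k-p,\,-k\},
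\end{equation}
where $p$ is an anchor of $k\in\mathcal N_+$. None of these meets $\Lambda$, which proves (i). Both \eqref{triads} and (i) remain true if some anchors are discarded.

\emph{Step 2: detuning.} For $k\in\mathcal N_+$, sum over its anchors to define
$$S_k=\sum_pY_{k,p},\qquad m_k=\sum_pm_{k,p}.$$
Put $S_{-k}=\overline{S_k}$ and $m_{-k}=m_k$. For $k\in\Lambda$ put $S_k=0$ and $m_k=0$. We claim that anchors can be discarded so that, with $g=c''NK^{-d}\geq1$,
\begin{equation}\label{gap}
{\rm dist}({\rm spec}\,m_k,{\rm spec}\,m_l)\geq g\qquad\mbox{for }k\in\mathcal N,\ l\in\Gamma_K,\ l\neq\pm k.
\end{equation}

Treat the elements of $\mathcal N_+$ one at a time. Let $E$ consist of $0$ and the eigenvalues already fixed, so that $|E|\leq CK^d$. Keep the first $i$ anchors of the current $k$. By Lemma \ref{pair} and the min-max principle, each of the $d-1$ ordered eigenvalues of $m_k$ grows by at least $1/4$ when $i$ grows by one. Hence at most $(d-1)|E|(8g+1)$ values of $i$ put an eigenvalue within distance $g$ of $E$. For small $c''$ this number is less than $N$, so some $i\in\{1,\ldots,N\}$ is admissible. From now on $\Lambda'$ is the reduced set, and $A=A_{\Lambda'}$.

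\emph{Step 3: the energy of a reservoir.} Let $p$ be an anchor of $k$ and $q=k-p$. By \eqref{triads},
$$Au_p=b_p(u_k\otimes u_{-q}+u_{-q}\otimes u_k),\qquad Au_q=b_q(u_k\otimes u_{-p}+u_{-p}\otimes u_k).$$
Therefore $AY_{k,p}=-M_{k,p}u_k$, where $M_{k,p}$ is an operator on the complexification of $k^\perp$. Its entries are quadratic forms in $u_{\pm p},u_{\pm q}$, with coefficients bounded by $CKR$. In particular, $M_{k,p}$ is independent of $u_k$. The antisymmetry of $A$ gives
$$\E[M_{k,p}]=-\E[AY_{k,p}\otimes u_{-k}]=\E[Y_{k,p}\otimes B^{\Lambda'}_{-k}]=m_{k,p}.$$

Define the renormalized energy of the reservoir by $\ren{M_k}=\sum_p(M_{k,p}-m_{k,p})$. Extend it to $-k$ by conjugation, and to $\Lambda$ by zero. With $f_k=B_k^{\Gamma_K}$ we then have, for all $k\in\Gamma_K$,
\begin{equation}\label{osc}
Au_k=S_k+f_k,\qquad AS_k=-m_ku_k-\ren{M_k}u_k .
\end{equation}
Both $S_k$ and $\ren{M_k}$ are sums of at most $N$ independent centered terms, while $f_k$ has at most $CK^d$ terms. Thus
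\begin{equation}\label{sizes}
\|S_k\|\leq CK\sqrt N,\qquad\|\ren{M_k}\|\leq CKR\sqrt N,\qquad\|f_k\|\leq CK^{d+1}.
\end{equation}

\emph{Step 4: a Wronskian.} Let $k,l$ be as in (ii), and put $F=S_k\otimes u_l-u_k\otimes S_l$. When we apply \eqref{osc}, the two terms $S_k\otimes S_l$ cancel. What remains is
$$AF=-J(u_k\otimes u_l)+\tilde\rho,$$
where $J=m_k\otimes{\rm Id}-{\rm Id}\otimes m_l$ and
$$\tilde\rho=-(\ren{M_k}u_k)\otimes u_l+u_k\otimes(\ren{M_l}u_l)+S_k\otimes f_l-f_k\otimes S_l.$$
By \eqref{gap}, the symmetric operator $J$ on $k^\perp\otimes l^\perp$ has an inverse of norm at most $1/g$. Set $G_{k,l}=-J^{-1}F$ and $\rho_{k,l}=J^{-1}\tilde\rho$. Then the identity in (ii) holds. By \eqref{hyper} and \eqref{sizes},
$$R^\theta\|G_{k,l}\|+\|\rho_{k,l}\|\leq\frac{CK^{d+2}R^{\theta_1}\sqrt N}{g}\leq CK^{3d+2}R^{\theta_1-d/2}.$$
By \eqref{beta}, this is at most $K^{-12d}$ for large $K$.
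\end{proof}

\begin{lemma}\label{lift}
Let $\Lambda,\Lambda'$ be as in Proposition \ref{step}, and let $F$ be a polynomial of degree at most $D\geq1$ in the modes of $\Lambda$. There is a polynomial $F'$ of degree at most $D+2$ in the modes of $\Lambda'$ such that
$$\|F'-F\|_1+\|A_{\Lambda'}F'-A_\Lambda F\|\leq C^DK^{-1}\|F\|.$$
\end{lemma}

\begin{proof}
Put $X=P_\Lambda B^{\Lambda'}$. By Proposition \ref{step}(i), only modes of $\Gamma_K$ occur in $X$, so $\|X\|\leq CK^{2d+1}$. The field $X-B^\Lambda$ consists of at most $CK^{2d}$ terms $b_{k+l}(u_k\otimes u_l)$, in which $k,l\in\Gamma_K$ are not both in $\Lambda$ and $k\neq-l$. The terms with $k=l$ vanish, because $k\cdot u_k=0$. Applying Proposition \ref{step}(ii) to the others, we get
$$X-B^\Lambda=A_{\Lambda'}G+\rho,\qquad R^\theta\|G\|+\|\rho\|\leq CK^{1-10d},$$
with $G$ and $\rho$ of degree at most $3$ and $4$. Define $F'=F-\nabla F\cdot G$. The Leibniz rule gives
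$$A_{\Lambda'}F'-A_\Lambda F=\nabla F\cdot\rho-\nabla^2F(X,G).$$
By H\"older's inequality and \eqref{hyper}, the norm of this expression is at most $C^DK^{2-8d}\|F\|$. Likewise, $\|\nabla F\cdot G\|_1\leq C^DR^\theta\|G\|\,\|F\|\leq C^DK^{1-10d}\|F\|$.
\end{proof}

\section{Proof of the main result}

We now iterate the construction, prove bounds that are uniform along the resulting sequence, and pass to the limit.

Fix a nonempty truncation $\Lambda_0\subset\Gamma_{R_0}$, with $R_0\geq2$. Take integers satisfying
\begin{equation}\label{Kn}
K_1\geq\max(K_*,R_0),\qquad K_{n+1}\geq R_n:=K_n^\beta\quad(n\geq1).
\end{equation}
Let $\Lambda_n$ be obtained from $\Lambda_{n-1}$ by Proposition \ref{step} with $K=K_n$. Write $u^n=u^{\Lambda_n}$, and let $I^n_{p,q}$ be its time integrated products. The modes of $u^n$ outside $\Lambda_n$ are zero.

The \emph{level} of a mode is $\ell(k)=\min\{j:k\in\Lambda_j\}$. For $j>\ell(k)$, put
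$$\mathcal P_j(k)=\{(p,q):\ p+q=k,\ p\neq q,\ \max(\ell(p),\ell(q))=j\}.$$
By Proposition \ref{step}(i), these pairs lie in $\Gamma_{K_j}\times\Gamma_{K_j}$, so $|\mathcal P_j(k)|\leq CK_j^d$. At most $|\Lambda_{\ell(k)}|+1$ pairs with sum $k$ belong to none of the sets $\mathcal P_j(k)$.

\begin{proposition}\label{uniform}
If $j>\ell(k)$ and $(p,q)\in\mathcal P_j(k)$, then for all $n$, all $T\geq1$ and all $t\leq1$,
$$\tn{I^n_{p,q}}_T\leq CT^2K_j^{-6d},\qquad\|I^n_{p,q}(t)\|\leq Ct^{3/4}K_j^{-3d}.$$
\end{proposition}

\begin{proof}
We may assume $n\geq j$. Put $\delta=K_j^{-12d}$. By Proposition \ref{step}(ii) and \eqref{hyper}, we have $u_p\otimes u_q=A_{\Lambda_j}F_j+\rho$, with $F_j$ cubic and $\|F_j\|_1+\|\rho\|\leq C\delta$.

For $i\geq j$, define $F_{i+1}=F_i'$ by Lemma \ref{lift}. The degree of $F_i$ is at most $2i+1$, so
$$\|F_{i+1}-F_i\|_1+\|A_{\Lambda_{i+1}}F_{i+1}-A_{\Lambda_i}F_i\|\leq\eps_i\|F_i\|_1,\qquad\eps_i=C^{2i+1}/K_{i+1}.$$
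Since $K_{i+1}\geq2^{2^i}$, we have $\sum_i\eps_i\leq C$. It follows that
$$\|F_n\|_1+\|u_p\otimes u_q-A_{\Lambda_n}F_n\|\leq C\delta .$$
Lemma \ref{ito} and the trivial bound from stationarity now give
$$\|I^n_{p,q}(t)\|\leq C\min\{(1+t)\delta,\ t\},\qquad t\geq0.$$
This implies the second assertion.

For the first, cover $[0,T]$ by at most $2T/\delta$ intervals $[t_i,t_i+\delta]$ with $0\leq t_i\leq T$. Then
$$\tn{I^n_{p,q}}_T^2\leq2\sum_i\|I^n_{p,q}(t_i)\|^2+2\sum_i\Big\|\int_{t_i}^{t_i+\delta}|u^n_p||u^n_q|\,\d r\Big\|^2\leq CT^3\delta.\qedhere$$
\end{proof}

\begin{corollary}\label{cor}
For $n\geq m\geq0$ and $T\geq1$,
\begin{equation}\label{close}
\E\sup_{t\leq T}|P_{\Lambda_m}u^n(t)-u^m(t)|\leq\exp(CT^2R_m^{d+2})/K_{m+1}.
\end{equation}
For each $k$, the sequence $(u^n_k)_n$ is tight in the space of continuous paths. Moreover,
\begin{equation}\label{sup}
\tn{u^n_k}_T^2\leq C_T\log R_m\qquad\mbox{if }k\in\Lambda_m,\ n\geq m\geq1.
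\end{equation}
\end{corollary}

\begin{proof}
Let $h$ be the process of Lemma \ref{gronwall} for $\Lambda_m\subset\Lambda_n$. Its components are $h_k=\sum_{j>m}\sum_{\mathcal P_j(k)}b_k(I^n_{p,q})$. Since $\Lambda_m\subset\Gamma_{K_{m+1}}$, Proposition \ref{uniform} gives
\begin{equation}\label{h}
\tn{h}_T\leq CT^2K_{m+1}^{d+1}\sum_{j>m}K_j^{-5d}\leq CT^2/K_{m+1}.
\end{equation}
Now \eqref{close} follows from Lemma \ref{gronwall}.

For $k\in\Lambda_m$, write $u^n_k=Z+h_k$, where
$$Z(t)=v_k+\int_0^t\big(B_k^{\Lambda_m}(u^n)-\lambda_ku^n_k\big)\d r+\sqrt{2\lambda_k}\,W_k(t).$$
On an interval of length $\tau\leq1$, the oscillation of $Z$ has fourth moment at most $CR_m^{4d+4}\tau^2$, uniformly in $n$. So the processes $Z$ are tight for fixed $m$. By \eqref{h}, the remainder $h_k$ is uniformly small when $m$ is large. Hence $(u_k^n)_n$ is tight.

Finally, take a grid of mesh $\tau=R_m^{-4d-4}$ in $[0,T]$. The largest oscillation of $Z$ over a grid interval has fourth moment at most $CT$. The variables $u^n_k(t)$ are Gaussian with covariance $\Pi_k$, so the expected maximum of $|u_k^n|^2$ over the grid is at most $C\log(2+T/\tau)$. Together with \eqref{h}, this proves \eqref{sup}.
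\end{proof}

\begin{lemma}\label{limit}
If a subsequence of $u^n$ converges in law in some space $C([0,\infty);H^{-s})$, then its limit is a Gibbs solution, and
\begin{equation}\label{limbounds}
\sum_{p+q=k}\tn{I_{p,q}}_T\leq C_T|\Lambda_{\ell(k)}|,\qquad\|\A_k(t)\|\leq C|k|\,|\Lambda_{\ell(k)}|\,t^{3/4}\quad(t\leq1).
\end{equation}
\end{lemma}

\begin{proof}
The limit $u$ is stationary, and its marginal law is $\mu$ because the sets $\Lambda_n$ exhaust $\Z^d_0$. Each $I_{p,q}$ is a continuous functional of the path. By Fatou's lemma, Proposition \ref{uniform} therefore holds for $u$. Sum its bounds over $\mathcal P_j(k)$ and over $j$. For the remaining pairs use $\tn{I_{p,q}}_t\leq Ct$. This gives \eqref{limbounds}, and hence (i) of Definition \ref{def}.

For $n\geq\ell(k)$, the Galerkin drift of the mode $k$ is $\A^n_k=\sum_{p+q=k}b_k(I^n_{p,q})$. By Proposition \ref{uniform}, the tails of this series are small in $\tn{\cdot}_T$, uniformly in $n$. So, along a further subsequence, $(u^n,(\A^n_k)_k,W)$ converges in law to $(u,(\A_k)_k,W)$. The integrated form of \eqref{galerkin} and the independence of the future increments of $W$ pass to the limit. This proves (ii).

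The process $-u^n(T-\cdot)$ has generator $\L_0+A_{\Lambda_n}$, because $B^{\Lambda_n}$ is even. It thus has the same law as $u^n$ on $[0,T]$. The same is then true of $u$, which proves (iii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $K_{n+1}=R_n$ for $n\geq1$ in \eqref{Kn}. If $\ell(k)=j\geq2$, then $|k|>K_{j-1}$, and so $R_j\leq|k|^{\beta^2}$. By \eqref{sup}, $\tn{u^n_k}_T^2\leq C\log(2+|k|)$ for all $n$ and $k$, with $C$ now depending also on $T$ and $K_1$. Thus, for $s>d/2$,
$$\lim_{K\to\infty}\ \sup_n\ \E\sup_{t\leq T}\|(1-P_{\Gamma_K})u^n(t)\|_{H^{-s}}^2=0 .$$
Since each mode is tight, $u^n$ is tight in $C([0,\infty);H^{-s})$. A diagonal subsequence converges in law for all $s>d/2$ at once. By Lemma \ref{limit} its limit is a Gibbs solution, and \eqref{limbounds} gives \eqref{poly} with $\kappa=1+d\beta^2$.

It remains to produce infinitely many laws. Let $f$ be a coordinate of a fixed mode $k$. For $\Lambda\ni k$, the correlation $c_\Lambda(t)=\E[f(u^\Lambda(t))f(u^\Lambda(0))]$ satisfies
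$$c_\Lambda''(0+)=\<(\L_0+A_\Lambda)f,(\L_0-A_\Lambda)f\>=\lambda_k^2-\|A_\Lambda f\|^2.$$
By Lemma \ref{pair}, this takes infinitely many values as $\Lambda$ runs through the balls. Hence the processes $f(u^\Lambda)$ on $[0,1]$ have infinitely many laws.

Now fix $\Lambda_0=\Lambda$ and let $K_1\to\infty$. By \eqref{close} with $m=0$, the laws of $f(u)$ on $[0,1]$, for the solutions just constructed, converge to the law of $f(u^\Lambda)$. So these laws form a set with infinite closure, which must itself be infinite.
\end{proof}

\section{Invariant flows and energy conditional measures}

When the scales are separated further, \eqref{close} makes $u^n$ a Cauchy sequence. In this section we use this to construct the flow, and then we condition on the energy as in \cite{FL}.

\begin{proof}[Proof of Theorem \ref{flow}]
Take $K_{n+1}=\lceil\exp(R_n^{d+3})\rceil$ for $n\geq1$. For each $T$, the right hand side of \eqref{close} is then summable in $m$. If $\ell(k)=m+1\geq2$, then $|k|>K_m$ and $\log R_{m+1}\leq C|k|^{\beta(d+3)}$. Choose $s$ with $2s=\beta(d+3)+d+2$. By \eqref{sup},
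$$\E\sup_{t\leq T}\|(1-P_{\Lambda_m})u^{m+1}(t)\|^2_{H^{-s}}\leq C_T\sum_{|k|>K_m}|k|^{-d-2}\leq C_TK_m^{-2}.$$
Hence $\sum_m\E\sup_{t\leq T}\|u^{m+1}-u^m\|_{H^{-s}}<\infty$, and $u^n$ converges almost surely. The limit $u(t)=\Phi_t(v,W)$ is adapted. By Lemma \ref{limit} and its proof, it is a Gibbs solution driven by $W$.

Put $\tau_tW=W(t+\cdot)-W(t)$. The maps
$$\Theta^n_t(v,W)=\big(u^n(t)+(1-P_{\Lambda_n})v,\ \tau_tW\big)$$
preserve the law of $(v,W)$, and $\Theta^n_{t+t'}=\Theta^n_{t'}\circ\Theta^n_t$ almost surely. They converge in probability to the measure preserving maps $\Theta_t=(\Phi_t,\tau_t)$.

Since $\Theta_t^n$ preserves the measure, the distance between $\Theta^n_{t'}\circ\Theta^n_t$ and $\Theta_{t'}\circ\Theta^n_t$ tends to zero in probability. For the same reason, Lusin's theorem shows that $\Theta_{t'}\circ\Theta^n_t\to\Theta_{t'}\circ\Theta_t$ in probability. Therefore $\Theta_{t+t'}=\Theta_{t'}\circ\Theta_t$ almost surely. As $\tau_tW$ is independent of the past, $u$ is a Markov process.

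If $\nu=0$, each Galerkin flow satisfies $\Phi^n_{-t}(v)=-\Phi^n_t(-v)$. The convergence thus extends to negative times, and the preceding argument gives the group law on $\R$. The proof that there are infinitely many laws is the same as for Theorem \ref{main}.
\end{proof}

Let $\nu=0$ and keep these truncations. With $D_n=(d-1)|\Lambda_n|$, the renormalized energy of the truncated fluid is
$$\mathcal H_n(v)=\frac{|P_{\Lambda_n}v|^2-D_n}{\sqrt{2D_n}}.$$
The Galerkin flow conserves it. So, for $a<b$ and large $n$, the energy conditional measure $\mu_n^{a,b}=\mu(\,\cdot\mid\mathcal H_n\in[a,b])$ defines another stationary Galerkin process.

\begin{corollary}
When $v$ has law $\mu_n^{a,b}$, the processes $u^n$ converge in law in $C([0,\infty);H^{-s})$ to the Gibbs solution of Theorem \ref{flow}.
\end{corollary}

\begin{proof}
For each truncation $\Lambda$, the central limit theorem shows that $(P_\Lambda v,\mathcal H_n)$ converges in law under $\mu$ to $(P_\Lambda v,\xi)$, where $\xi$ is an independent standard Gaussian variable. Consequently the densities $\varrho_n=\d\mu_n^{a,b}/\d\mu$ are uniformly bounded for large $n$. They converge to $1$ weakly-$*$ in $L^\infty(\mu)$, as one sees by testing against bounded continuous cylinder functions. For a bounded continuous functional $\Psi$ of the path, almost sure convergence then gives
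$$\E_\mu[\varrho_n\Psi(u^n)]=\E_\mu[\varrho_n\Psi(u)]+o(1)\longrightarrow\E_\mu\Psi(u).\qedhere$$
\end{proof}

The microcanonical and canonical dynamics therefore have the same limit. This differs from the two dimensional situation of \cite{FL}, where the renormalized energy remains a function of the limiting field.

\section{Spherical truncations and open questions}

The sets $\Lambda_n$ are far from round. For the Landau--Lifshitz equations they cannot be replaced by balls, as we now show with the resolvent method of \cite{LQSY}. The underlying enhancement of the viscosity appears in the large scale analyses \cite{CK,JP}.

\begin{proposition}
Let $d\geq3$, $\nu>0$ and $1\leq\theta<d/2$. No subsequence of $u^{\Gamma_K}$ converges to a Gibbs solution as $K\to\infty$, even in the sense of finite dimensional distributions.
\end{proposition}

\begin{proof}
Fix a coordinate $f$ of a mode $k$. In this proof the constants may depend on $k$. Put $A=A_{\Gamma_K}$ and, for $\gamma\geq1$, define $\|F\|_\pm^2=\<F,(\gamma-\L_0)^{\pm1}F\>$. With $\psi=(\gamma-\L_0-A)^{-1}f$, the energy inequality reads
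$$\|\psi\|_+^2\leq\<f,\psi\>=\int_0^\infty{\rm e}^{-\gamma t}c_{\Gamma_K}(t)\,\d t=:J_K(\gamma).$$
If $G$ is a polynomial in the second Wiener chaos of the modes in $\Gamma_K$, then $\<\psi,(\gamma-\L_0+A)G\>=\<f,G\>=0$. Thus $J_K(\gamma)=\<\psi,f+AG\>+\<\psi,(\gamma-\L_0)G\>$, and so
\begin{equation}\label{res}
J_K(\gamma)^{1/2}\leq\|f+AG\|_-+\|G\|_+.
\end{equation}

Let $Q$ be the part of $Af$ that comes from pairs with $|p|,|q|\geq K/4$. By Lemma \ref{pair}, $\|Q\|^2\geq cK^d$. Take $G=aQ/\|Q\|^2$ with a fixed $a>0$. Then $\|G\|_+^2\leq Ca^2(\gamma+K^{2\theta})K^{-d}$, which tends to zero.

The odd cubic polynomial $AG$ has components in the first and third chaos. By antisymmetry, the first is $-af+af'$, where $f'$ involves only the modes $\pm k$, is orthogonal to $f$, and satisfies $\|f'\|\leq C$.

The third component is obtained by applying $A$ to one factor in each monomial of $G$ and taking the Wick product with the other. On the first chaos, $A$ has norm at most $CK^{1+d/2}$, because the $B_l^{\Gamma_K}$ are mutually orthogonal with mean square at most $CK^{d+2}$. Hence the third component has norm at most $CK^{1+d/2}\|G\|\leq CaK$. Each of its monomials retains a mode of length at least $K/4$. So its $\|\cdot\|_-$ norm is at most $CaK^{1-\theta}\leq Ca$.

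Inserting these bounds in \eqref{res}, we obtain
$$\limsup_{K\to\infty}J_K(\gamma)\leq\frac{1-2a}{\gamma+\lambda_k}+C_1a^2=\frac1{\gamma+\lambda_k}-\frac1{C_1(\gamma+\lambda_k)^2}$$
for $a=1/(C_1(\gamma+\lambda_k))$, with $C_1$ independent of $\gamma$.

For a Gibbs solution, on the other hand, (i) and (ii) of Definition \ref{def} give $\E[f(u(t))f(u(0))]=1-\lambda_kt+o(t)$. The Laplace transform of this correlation is $(\gamma+\lambda_k)^{-1}+o(\gamma^{-2})$ as $\gamma\to\infty$. Correlations converge along with finite dimensional distributions, since the marginals are Gaussian. We thus reach a contradiction for large $\gamma$.
\end{proof}

Our results settle existence and show that the limit depends on how the cutoff is removed. They do not select a physically preferred solution. We do not know how spherical truncations behave when $\nu=0$, nor whether the Euler flows of Theorem \ref{flow} can be ergodic. The cases $d=2$ and $\theta=d/2$ are also not covered, since the factor $R^{\theta_1-d/2}$ in Proposition \ref{step} gives no gain there.

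\end{document}
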